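\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\U}{{\mathbb U}}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Free rational curves, the Frobenius trace and the canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}
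\maketitle
\tableofcontents

\section{Introduction}

In this paper we study how the canonical class of a variety in
characteristic $p$ controls its free rational curves. A complex
projective manifold carries a free rational curve exactly when its
canonical class is not pseudo-effective (see \cite{BDPP}, \cite{MM}).
In characteristic $p$ the same hypothesis still produces a covering
family of rational curves (see \cite{FL}), but it can happen that none
of them is free. We show that this happens only when $p$ is small
compared with the dimension. If $p$ exceeds a constant depending only
on $n$, then a normal projective $n$-fold whose canonical divisor is not
pseudo-effective is separably uniruled (see Corollary~\ref{free}). In
fact it is birational to a fibration whose generic fibre is smooth,
separably rationally connected and of bounded degree (see
Theorem~\ref{main}). There is no hypothesis on singularities, degree or
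liftability. The proof uses neither resolution of singularities nor
the minimal model program in characteristic $p$.

Our main application concerns the following question of Mumford (see
\cite[IV.3.8.1]{Kol}).

\begin{question}\label{mumford}
Let $X$ be a smooth projective variety such that
$H^0(X,(\Omega^1_X)^{\otimes m})=0$ for every $m>0$. Is $X$ rationally
connected?
\end{question}

Over the complex numbers a positive answer follows from the
non-vanishing conjecture. The numerical form of the question, in which
one excludes pseudo-effective subsheaves rather than sections, is a
theorem of Campana, Demailly and Peternell (see \cite{CDP}). We prove
the numerical form in the same range of characteristics, as a
characterization of \emph{separable} rational connectedness (see
Theorem~\ref{criterion}). We answer Question~\ref{mumford} itself for
fourfolds whose canonical class is not pseudo-effective; in general we
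only reduce it to resolution and non-vanishing (see
Corollary~\ref{fourfolds}).

The earlier results known to us concern special Fano varieties or
dimension at most three. Koll\'ar asked whether smooth Fano varieties
are separably rationally connected; see \cite{Zhu} for general
hypersurfaces and \cite{LT} for a survey. For threefolds one has the
minimal model program (see \cite{HX}), generic smoothness of Mori fibre
spaces for $p\geq 11$ (see \cite{PW}), and results on rational
connectedness and boundedness (see \cite{GLP}, \cite{Jiang}). In
characteristic zero the fibration of Theorem~\ref{main} is supplied by
\cite{BCHM} and Birkar's boundedness theorem \cite{Bir21}.

The method is to add the canonical divisor to a big divisor until
adjunction terminates. Several of the ideas are borrowed. The use of an
adjoint system to differentiate sections goes back to \cite{Dem} and
\cite{ELN}. The passage from a gap between base loci to a fibration
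comes from \cite{EKL} and \cite{HK}, and our invariants $\eps_r$ are
essentially the successive minima of \cite{AI}. The trace of Frobenius
replaces vanishing theorems, as in \cite{MS} and \cite{Sch}. The
induction in Section~\ref{adjunction} is modelled on Siu's proof of the
invariance of plurigenera \cite{Siu}. Its purpose, to rule out bounded
subvarieties with pseudo-effective canonical class, has a counterpart
in \cite[Section 4]{Bir19}.

We fix an algebraically closed field $k$ of characteristic $p>0$. The
letter $q$ always denotes a power of $p$, and $J^{[q]}$ is the ideal
generated by the $q$-th powers of the elements of an ideal $J$.
Varieties are integral and divisors are Weil divisors. For free and
very free curves, and for separably uniruled and separably rationally
connected varieties, we follow \cite{Kol}. Over a field which is not
algebraically closed these notions are understood geometrically.

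\section{The trace of Frobenius}

Let $X$ be a normal projective variety of dimension $n$ over an
algebraically closed field of characteristic $p$. We regard $H^0(X,L)$
as the space of rational functions $\phi$ with $\dv\phi+L\geq0$. A
finite dimensional space of rational functions is \emph{birational} if
the ratios of its elements generate the function field. It is
\emph{generically finite} if these ratios contain a transcendence
basis. A divisor $L$ is \emph{big} if some $H^0(X,mL)$ with $m>0$ is
generically finite; equivalently, a multiple of $L$ is linearly
equivalent to the sum of an ample and an effective divisor. It is
\emph{pseudo-effective} if $mL+H$ is big for all $m>0$, where $H$ is
ample.

Fix a nonzero rational $n$-form $\omega$ and put $K_X=\dv\omega$. For
$q=p^e$ let $T(\phi)=C^e(\phi\omega)/\omega$, where $C$ is the Cartier
operator. This is a surjective additive endomorphism of the function
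field. The formula for $C$ in local coordinates (see
\cite[Section 3]{MS}) gives the following.

\begin{enumerate}
\item[(T1)] $T(\psi^q\phi)=\psi T(\phi)$, and $T$ maps $H^0(X,K_X+qL)$
into $H^0(X,K_X+L)$.
\item[(T2)] Let $y$ be a smooth point outside the support of $K_X$, and
let $w\in\O_y\setminus\fm_y^{[q]}$. Then $T(w\O_y)=\O_y$.
\item[(T3)] At such a point let $z_1,\dots,z_s$ be part of a regular
system of parameters, defining a subvariety $F$. Write
$\omega=\omega'\wedge dz_1\wedge\dots\wedge dz_s$ and define $T_F$ by
means of $\omega'|_F$. Then
$T((z_1\cdots z_s)^{q-1}\phi)|_F=T_F(\phi|_F)$ for $\phi\in\O_{X,F}$.
\end{enumerate}

\begin{lemma}\label{birational}
If $H^0(X,L)$ is generically finite, then $H^0(X,K_X+(n+2)L)$ is
birational.
\end{lemma}

\begin{proof}
Choose $f_0,\dots,f_n\in H^0(X,L)$ such that the $f_i/f_0$ form a
transcendence basis, and let $k_0$ be the field they generate. As $L$
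is big, some $H^0(X,K_X+jL)$ spans the function field over $k_0$. For
$q\geq j$, multiply this space by the monomials of degree
$(n+1)q-j\geq nq$ in the $f_i$. We find that $H^0(X,K_X+(n+1)qL)$ spans
the function field over $k_0^q$. By (T1), $H^0(X,K_X+(n+1)L)$ spans it
over $k_0$. Multiplying once more by the $f_i$ gives the result.
\end{proof}

In the next two lemmas $Y$ is smooth and projective of dimension
$r\geq1$, and $G$ is an effective very ample divisor on $Y$. Degrees
are taken with respect to $G$. Let $S_e\subset H^0(Y,eG)$ be spanned by
the products of $e$ elements of $H^0(Y,G)$. A finite linear projection
to $\P^r$ shows that
\begin{equation}\label{cone}
\text{if $P\geq0$ has degree $e$, then $\dv w+eG\geq P$ for some
$0\neq w\in S_e$.}
\end{equation}

\begin{lemma}\label{veryample}
Let $g$ and $e\geq2rq$ be integers. Let $w$ be a nonzero rational
function such that $D=\dv w+K_Y+(gq-e)G$ is effective of degree less
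than $q$. Then $T_Y(wS_e)$ is a very ample subsystem of
$H^0(Y,K_Y+gG)$.
\end{lemma}

\begin{proof}
The divisor $D$ has multiplicity less than $q$ at every point. By (T2),
the map $\phi\mapsto T_Y(w\phi)$ is therefore a surjection of sheaves
$\O_Y(eG)\to\O_Y(K_Y+gG)$. Let $J$ be the ideal of a subscheme of
length two. Then $J^{[q]}$ contains an ideal of the form
$\fm_y^{rq}\fm_{y'}^{rq}$ with $y\neq y'$, or $\fm_y^{(r+1)q}$. So
$S_e$ maps onto $\O_Y(eG)\otimes\O_Y/J^{[q]}$, and $T_Y(wS_e)$ maps
onto $\O_Y(K_Y+gG)\otimes\O_Y/J$.
\end{proof}

\begin{lemma}\label{ideals}
Suppose that $K_Y$ is pseudo-effective, and let $i_0>0$. There are
nonzero, globally generated fractional ideals $\A_0,\dots,\A_{i_0}$ on
$Y$ such that
\[
\A_0=\O_Y(K_Y+(r+1)G),\qquad \A_{i+1}\subset\A_i(K_Y).
\]
\end{lemma}

\begin{proof}
For a $\Q$-divisor $\Delta\geq0$ the test ideal $\tau(\Delta)$ is
nonzero, and it decreases as $\Delta$ increases. If $L-K_Y-\Delta$ is
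ample, then $\tau(\Delta)\otimes\O_Y(L+rG)$ is globally generated (see
\cite[Section 4]{Sch}). Choose a rational number $0<\eta<1/i_0$ and an
effective $\Delta\sim_\Q K_Y+\eta G$, and put
$\A_i=\tau(i\Delta)\cdot\O_Y((i+1)K_Y+(r+1)G)$.
\end{proof}

\section{Varieties of bounded degree}

This section contains everything that we take from characteristic
zero. Let $V$ be a smooth projective variety over a field $E$. We say
that $V$ is \emph{tame} if, over every discrete valuation ring $R$ with
fraction field $E$, it has a regular, proper, flat model which is
smooth over $R$ at all regular points of the special fibre. We say that
a field extension is \emph{$N$-good} if it has the form $E(V)/E$, where
$V$ is smooth, projective, tame, separably rationally connected, of
positive dimension, and of degree at most $N$ in some projective
embedding. Tameness is needed only in Section~\ref{towers}.

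\begin{proposition}\label{bounded}
Given $n$ and $d$ there is an integer $l$ with the following property.
Let $E$ be a field of characteristic $p>l$, let $1\leq r\leq n$, and
let $Y_0\subset\P^{r+1}_E$ be a geometrically integral hypersurface of
degree at most $d$. Then $Y_0$ is birational to a smooth projective
$Y/E$ carrying an effective very ample divisor $G$ with $G^r\leq l$,
such that:
\begin{enumerate}
\item each of $H^0(Y,G)$ and $H^0(Y,K_Y+(r+2n+2)G)$, multiplied by a
suitable nonzero rational function, consists of polynomials of degree
at most $l$ in affine coordinates on $Y_0$;
\item either $K_Y$ is geometrically pseudo-effective, or $E(Y)$ is an
$l$-good extension of a subfield containing $E$.
\end{enumerate}
\end{proposition}

\begin{proof}
The hypersurfaces in question are parametrized by a constructible
subset of a scheme of finite type over $\Z$. By noetherian induction it
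is enough to treat the points of a dense open subset of an integral
stratum $S$. Strata of positive characteristic are discarded by
enlarging $l$. So suppose that $S$ has characteristic zero at its
generic point. Over that point choose $Y$ by Hironaka's theorem, and
choose $G$ and $l$ so that (1) holds. After shrinking $S$ these data
spread out to a smooth projective family, compatibly with base change.
If $K_Y$ is pseudo-effective on the generic fibre, it is so on all
fibres by semicontinuity.

Otherwise $Y$ is uniruled by \cite{BDPP}. Its maximal rationally
connected fibration $Y\dashrightarrow B$ (see \cite[IV.5]{Kol}) then
has fibres of positive dimension. The function fields of $Y$ and $B$
are finitely generated over $\Q$. By weak toroidalization \cite{ADK},
they have smooth projective models $\bar Y$ and $\bar B$ over $\Q$,
with strict normal crossings boundaries, such that $\bar Y\to\bar B$ is
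a log smooth morphism. Spread this morphism out over $\Z[1/l!]$,
enlarging $l$. Over a dense open set $B^\circ$ disjoint from the
boundary, its fibres are smooth and of bounded degree. We may also
assume that they are separably rationally connected, since a very free
curve spreads out. Shrink $S$ again. For every $E$-point $s$ of $S$,
the generic point of $B_s$ now maps into $B^\circ$, and the fibre $V$
of $\bar Y$ over $E'=E(B_s)$ has function field $E(Y_s)$.

It remains to see that $V$ is tame; a similar use of toroidalization
occurs in \cite{Den}. Let $R$ be a discrete valuation ring with
fraction field $E'$. The $E'$-point of $B^\circ$ extends to
$\operatorname{Spec}R\to\bar B$, which is a morphism of log schemes for
the standard log structure on $R$. The fine and saturated pull-back of
$\bar Y$ is a proper log smooth model of $V$. A log blow-up which does
not change $V$ makes it regular with normal crossings boundary, and it
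remains log smooth (see \cite{Kato}, \cite{Niz}). At a regular point of
the special fibre there is, \'etale locally, a chart
$\mathbb N\to\mathbb N^j$ which is the inclusion of a factor. Log
smoothness at such a point implies smoothness.
\end{proof}

\section{Base loci at a generic point}

Let $X/k$ be a normal projective variety of dimension $n$. Fix an
algebraically closed extension $\U$ of $k$ of infinite transcendence
degree. A point of $X(\U)$ is \emph{generic} if it lies over the
generic point of $X$. Generic points are smooth and conjugate under
$\operatorname{Aut}(\U/k)$, and every element of $k(X)^\times$ is a
unit at each of them. For a divisor $L$ on $X$ we put
$\Gamma(L)=H^0(X,L)\otimes_k\U$.

Let $x$ be generic and let $t>0$. Consider all $s\in\Gamma(jL)$, for
all $j\geq1$, such that $\mult_xs\geq tj$. Let $B(L,x,t)\subset X_\U$
be the closure of the set of generic points at which they all vanish.
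This closed set contains $x$, is defined over $k(x)$, and increases
with $t$. Any one sufficiently divisible $j$ suffices to define it. Put
\[
\eps_r(L)=\inf\{t>0:\ \dim_xB(L,x,t)\geq r\},\qquad 0\leq r\leq n+1.
\]
These numbers do not depend on $x$, and $\eps_0(L)=0$,
$\eps_{n+1}(L)=\infty$.

If $uA-L$ is big and $s\in\Gamma(jL)$, then $\theta s^m\in\Gamma(ujmA)$
for some $m>0$ and $\theta\in k(X)^\times$. It follows that
\begin{equation}\label{compare}
B(A,x,t)\subset B(L,x,ut),\qquad \eps_r(L)\leq u\,\eps_r(A).
\end{equation}

In the rest of this section and in the next, $A$ is a divisor such that
$H^0(X,A)$ is birational and $A-K_X$ is big. We put $c=2n+4$.

\begin{lemma}\label{differentiate}
Let $x,y$ be generic points with $y\in B(A,x,t)$. Let $u$ be a positive
integer such that $uA-L$ is big or zero. For $0\neq s\in\Gamma(jL)$ we
have
\[
\mult_ys\ \geq\ \frac{\mult_xs-ujt}{1+ct}.
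\]
\end{lemma}

\begin{proof}
Replacing $s$ by $\theta s^m$, we may assume that $L=A$ and $u=1$.
Choose $f_0,\dots,f_n\in H^0(X,A)$ such that the $\xi_i=f_i/f_0$ form a
separating transcendence basis. The $\xi_i$ are \'etale coordinates at
every generic point. Let $\partial^{[\alpha]}$ be the corresponding
Hasse derivatives, and let
\[
W=f_0^{n+1}d\xi_1\wedge\dots\wedge d\xi_n/\omega\in H^0(X,K_X+(n+1)A).
\]
We claim that for $|\alpha|=\mu$,
\begin{equation}\label{derivative}
s'=W^{2\mu}f_0^j\,\partial^{[\alpha]}(s/f_0^j)\in
\Gamma\bigl(jA+2\mu(K_X+(n+1)A)\bigr).
\end{equation}

This can be checked locally on the smooth locus. So trivialize $A$,
choose \'etale coordinates $v_1,\dots,v_n$, and use them to trivialize
$K_X$. Add a variable $v_0$ and put $\Phi=(v_0f_0,\dots,v_0f_n)$. Let
$\mathsf M$ be the Jacobian matrix of $\Phi$, with adjugate
$\mathsf M^*$ and determinant $\delta=v_0^nW$. Taylor expansion gives
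\[
\Phi(v+\delta\eta)=\Phi(v)+\delta\,\mathsf M\eta+\delta^2Q(\eta),
\]
where $Q$ is a power series of order at least two with regular
coefficients. The equation $\eta+\mathsf M^*Q(\eta)=\mathsf M^*\zeta$
has a power series solution $\eta(\zeta)$ with regular coefficients and
no constant term. It satisfies
$\Phi(v+\delta\eta(\zeta))=\Phi(v)+\delta^2\zeta$. Substitute
$v+\delta\eta(\zeta)$ into $v_0^js$, and set $\zeta_0=0$ and $v_0=1$.
The coefficient of $\zeta^\alpha$ is regular, and it equals
$W^{2\mu}f_0^{j-\mu}\partial^{[\alpha]}(s/f_0^j)$. This proves
\eqref{derivative}.

Now take $\mu=\mult_ys$ and choose $\alpha$ with $s'(y)\neq0$. Since
$A-K_X$ is big, $\theta s'^m\in\Gamma(m(j+c\mu)A)$ for suitable $m$ and
$\theta\in k(X)^\times$. As $y\in B(A,x,t)$, we must have
$\mult_xs'<t(j+c\mu)$. But $\mult_xs'\geq\mult_xs-\mu$, and the lemma
follows.
\end{proof}

\begin{lemma}\label{interpolate}
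Let $S$ be a finite set of generic points which are isolated common
zeros of $s_1,\dots,s_n\in\Gamma(jA)$. Then for $m\gg0$ the map
\[
\Gamma(2nmjA)\to\prod_{y\in S}\O_y/(s_1^m,\dots,s_n^m)
\]
is surjective.
\end{lemma}

\begin{proof}
Let $X'$ be the closure of the image of $X_\U$ under $|jA|$. It is
isomorphic to $X_\U$ near $S$. The $s_i$ are linear forms on $X'$; let
$\fb$ be the ideal they generate. On the blow-up of $\fb$, the inverse
image of $\fb(2)$ is ample. Hence $H^1(X',\fb^{e}(2e))=0$ for $e\gg0$,
by Serre vanishing. For large $e$ the sections of $\O_{X'}(2e)$ are
polynomials, so they belong to $\Gamma(2ejA)$. Take $e=nm$ and note
that $\fb^{nm}\subset(s_1^m,\dots,s_n^m)$.
\end{proof}

\section{A fibration with bounded fibres}

We now show that a wide gap between $\eps_r(A)$ and $\eps_{r+1}(A)$
comes from a separable fibration. Let $F\ni x$ be a subvariety of
$X_\U$ defined over the algebraic closure of $k(x)$. By a \emph{generic
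point of $F$} we mean a point of $F(\U)$ which is generic over that
field. Such a point is also a generic point of $X$. For an integer
$t\geq1$ we put
\begin{gather*}
t_\mu=t+\mu(1+ct),\qquad d=(2nt_1)^n,\\
c_1=2n(n+1)+1,\qquad M=((c_1+1)t)^n+1.
\end{gather*}

\begin{proposition}\label{fibration}
Suppose that $\eps_r(A)<t$, $\eps_{r+1}(A)>t_M$ and $p\geq M$. Then
there is a dominant rational map $\pi:X\dashrightarrow Z$ such that
$k(X)/k(Z)$ is a regular extension of transcendence degree $r$. For
generic $x$, the closure $F$ of the fibre through $x$ satisfies:
\begin{enumerate}
\item $F\subset B(A,x,t)$;
\item if $h_\nu\in\Gamma(j_\nu A)$ for $1\leq\nu\leq r$, with
$j_\nu\geq1$, then at most $d\,j_1\cdots j_r$ generic points of $F$ are
isolated common zeros of the $h_\nu|_F$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $F$ be an $r$-dimensional component of $B(A,x,t)$ through $x$, with
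ideal $I$. For $1\leq\mu\leq M$ it is also a component of
$B(A,x,t_\mu)$. By Lemma~\ref{differentiate},
\begin{equation}\label{along}
s\in\Gamma(jA),\ \mult_xs\geq t_\mu j\quad\Longrightarrow\quad
s\in I^{\mu j}\text{ at every generic point of }F.
\end{equation}

We first prove (2) for this $F$. Let $S$ be the set of zeros in
question. Take $j$ sufficiently divisible, and take general
$s_1,\dots,s_{n-r}\in\Gamma(jA)$ of multiplicity at least $t_\mu j$ at
$x$. The linear system in which they move has base locus $F$ near $S$.
So the points of $S$ are isolated common zeros of the $s_i$ and the
$h_\nu^{j/j_\nu}$. By Lemma~\ref{interpolate} and \eqref{along}, the
map
\begin{equation}\label{onto}
\Gamma(2nmjA)\to\prod_{y\in S}
\O_y/\bigl(I^{\mu mj}+(h_1^{mj/j_1},\dots,h_r^{mj/j_r})\bigr)
\end{equation}
is surjective for $m\gg0$. Take $\mu=1$. Each factor on the right has
length at least $(mj)^n/((n-r)!\,j_1\cdots j_r)$. By \eqref{along} the
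kernel contains all sections of multiplicity at least $2nmjt_1$ at $x$.
So the image has dimension at most $(2nmjt_1)^n/n!+O(m^{n-1})$. This
gives (2).

Next let $y$ be a generic point of $F$. Since $M\geq t$, \eqref{along}
shows that $B(A,y,t)\subset B(A,x,t_M)$. Near $y$ the second set is
$F$, and the first has dimension $r$. So $F$ is the only component of
$B(A,y,t)$ through $y$. By conjugacy, for every generic $x'$ there is a
unique component $F_{x'}$ of $B(A,x',t)$ through $x'$. We have shown
that $F_y=F_x=F$.

We now show that $F$ is defined over $k(x)$. By uniqueness, $F$ is the
reduced base change of an integral subscheme $F_0\subset X_{k(x)}$. Let
$\fp$ be the ideal of $(F_0)_\U$. Its multiplicity $e$ along $F$ is a
power of $p$, and we must prove that $e=1$. Choose
$h_1,\dots,h_r\in\Gamma(A)$ whose restrictions to $F$ have an isolated
common zero at $y$. Put $\fq=I^M+(h_1,\dots,h_r)\subset\O_y$. Apply
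\eqref{onto} with $\mu=M$ and $m=\lceil(n+1)q/j\rceil$, where $q\gg0$.
The ideal in \eqref{onto} lies in $\fq^{[q]}$, because
$I^{(M+n)q}\subset(I^M)^{[q]}$. Multiplying by a nonzero element of
$H^0(X,K_X+(c_1q-2nmj)A)$, we see that $\Gamma(K_X+c_1qA)$ maps onto
$\O_y/\fq^{[q]}$. By (T1) and (T2), $\Gamma(K_X+c_1A)$ maps onto
$\O_y/\fq$.

The sections in $\Gamma(K_X+c_1A)$ of multiplicity at least $(c_1+1)t$
at $x$ form a subspace of codimension less than $M$. They vanish on $F$
by \eqref{compare}. The subspace is defined over $k(x)$, so it lies in
$\fp$. Thus $\O_y/(\fp+\fq)$ has length less than $M$. This length is
at least the length of $\O_{X_\U,F}/(\fp+I^M)$, which is at least
$\min(M,e)$ by Nakayama's lemma. Hence $e<M\leq p$, and $e=1$.

It follows that $x'\mapsto[F_{x'}]$ is a rational map $\pi$ from $X$ to
its Hilbert scheme. Let $Z$ be the closure of the image, and put
$z=\pi(x)=\pi(y)$. Then $F$ descends to a geometrically integral
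variety over $k(z)$, of which $y$ is a generic point. Since
$k(z)\subset k(y)$, the function field of this variety is $k(y)$. So it
is birational to the generic fibre of $\pi$, and the proof is complete.
\end{proof}

Keep this notation. Put $s=n-r$, and let $z_1,\dots,z_s$ be any regular
system of parameters of $Z_\U$ at $\pi(x)$. They generate $I$ at the
generic points of $F$.

\begin{lemma}\label{leading}
Let $J\subset\O_{X_\U,F}$ be generated by monomials in the $z_i$, and
let $z^\beta\notin J$ be a monomial with $Iz^\beta\subset J$. Suppose
that $\sigma\in\Gamma(L)$ satisfies $\sigma\equiv uz^\beta$ modulo $J$,
with $u\in\U(F)$. Then $u\in\Gamma(L)|_F$.
\end{lemma}

\begin{proof}
Choose $\phi_1,\dots,\phi_m\in H^0(X,L)$ forming a basis of the
$k(Z)$-span of $H^0(X,L)$. Their restrictions to $F$ are linearly
independent over $\U$, since $k(X)\otimes_{k(Z)}\U\subset\U(F)$. The
section $\sigma$ is a combination of the $\phi_i$ with coefficients in
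$k(Z)\otimes_k\U$, and these coefficients are regular at $\pi(x)$.
Expanding them gives $\sigma=\sum z^\alpha\psi_\alpha$, with
$\psi_\alpha$ in the $\U$-span of the $\phi_i$. Suppose that $\alpha$
is minimal with $z^\alpha\notin J+(z^\beta)$ and $\psi_\alpha\neq0$.
Since $\sigma\in J+(z^\beta)$, we get $\psi_\alpha|_F=0$, which is
impossible. Thus $\sigma\equiv z^\beta\psi_\beta$ modulo $J$, and
$u=\psi_\beta|_F$.
\end{proof}

\section{On the termination of adjunction}\label{adjunction}

This section is devoted to the proof of the main result.

\begin{theorem}\label{main}
For every $n$ there is an integer $N(n)$ with the following property.
Let $p>N(n)$, and let $X/k$ be a normal projective variety of dimension
at most $n$ such that $K_X$ is not pseudo-effective. Then $k(X)$ is an
$N(n)$-good extension of a subfield containing $k$.
\end{theorem}

We may assume that $\dim X=n$. Fix an ample divisor $H$, and let
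$\lambda$ be the supremum of the rational numbers $u$ such that
$H+uK_X$ is big. Then $0<\lambda<\infty$. We call a divisor
$A=aH+bK_X$, with positive integers $a,b$, \emph{admissible} if
$b/a\geq\lambda/2$ and $H^0(X,A)$ is generically finite. Admissible
divisors exist. If $A$ is admissible, then $lA-iK_X$ is big for
$0\leq i\leq lb$ and $l\geq1$, being a nonzero, nonnegative combination
of $A$ and $H$. In particular $A-K_X$ is big. Since $\lambda\leq2b/a$,
we also have, for $i\geq0$,
\begin{equation}\label{stop}
L=lA+iK_X\text{ big}\quad\Longrightarrow\quad
i\leq lb\ \text{ and }\ 2lA-L\text{ is big}.
\end{equation}
Let $e_r$ be the infimum of $\eps_r(A)$ over all admissible $A$.

\begin{proposition}\label{gap}
Given $n$ and $t'$ there is an integer $N=N(n,t')$ such that the
following holds for $0\leq r\leq n$. If $p>N$, $e_r<t'$ and
$e_{r+1}>N$, then $k(X)$ is an $N$-good extension of a subfield
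containing $k$.
\end{proposition}

\begin{proof}
By a constant we mean a number depending only on $n$ and $t'$. We take
$N$ larger than all the constants which occur.

Choose an admissible $A_0$ with $\eps_r(A_0)<t'$, and put
\[
A=K_X+(n+2)A_0=aH+bK_X.
\]
By Lemma~\ref{birational}, $H^0(X,A)$ is birational and $A$ is
admissible. By \eqref{stop} and \eqref{compare}, $\eps_r(A)<t$ for a
constant integer $t$. So Proposition~\ref{fibration} gives $\pi$, $F$
and a constant $d$. By part (2) of that proposition, the image of $F$
under $|A|$ has degree at most $d$. Project the image of the generic
fibre birationally onto a hypersurface over $E=k(Z)$, and apply
Proposition~\ref{bounded}. We obtain a constant $l$ and a pair $(Y,G)$.
We are done unless $K_Y$ is pseudo-effective. We assume that it is and
derive a contradiction. This includes the case $r=0$, in which $Y$ is a
point, $l=1$, and the assertions below about divisors on $Y$ are empty.

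Extend scalars from $E$ to $\U$ by means of $\pi(x)$, so that $Y$ is
birational to $F$. Define $K_Y$ and $T_Y=T_F$ as in (T3); the divisor
$K_Y$ does not depend on the choice of $z_1,\dots,z_s$. Put
\[
g=2n+1,\qquad L_i=lA+iK_X,\qquad \Lambda_i=\Gamma(L_i)|_F\subset\U(Y).
\]
Take the fractional ideals $\A_i$ of Lemma~\ref{ideals} with
$i_0=lb+1$. By Proposition~\ref{bounded}(1) we may multiply all of them
by one rational function so that $\A_0(gG)\subset\Lambda_0\O_Y$. We
shall prove by induction on $i\leq i_0$ that
\begin{equation}\label{induction}
L_i\text{ is admissible},\qquad\Lambda_i\text{ is birational on }Y,
\qquad\A_i(gG)\subset\Lambda_i\O_Y.
\end{equation}
This holds for $i=0$, and for $i=i_0$ it contradicts \eqref{stop}.
Assume it for some $i<i_0$, and write $L=L_i$, $\Lambda=\Lambda_i$. By
\eqref{stop}, $2lA-L$ is big.

\smallskip
\emph{Step 1: degrees on $Y$.} Let $P_j$ be the smallest divisor on $Y$
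such that $\Gamma(jL)|_F\subset H^0(Y,P_j)$. We claim that
\begin{equation}\label{degree}
\deg P_j\leq Cj,\qquad C=2dl^r.
\end{equation}
Since $mP_j\leq P_{mj}$, we may assume that there is a nonzero
$\theta\in H^0(X,j(2lA-L))$. Let $h\in\Gamma(jL)$ be generic, and put
$h_1=\theta h\in\Gamma(2ljA)$. By Proposition~\ref{bounded}(1), a
subspace of $\Gamma(lA)$ restricts to $H^0(Y,G)$ times a fixed rational
function. Let $h_2,\dots,h_r$ be generic elements of this subspace.
The system $\Gamma(jL)|_F$ is birational and has no fixed component in
$|P_j|$. By Bertini's theorem the $h_\nu|_F$ have $\deg P_j$ distinct
isolated common zeros which are generic points of $F$. Now apply
Proposition~\ref{fibration}(2).

\smallskip
\emph{Step 2: a section of small degree in the socle.} Put
\[
M_1=2(n+1)(C+g)l,\qquad t''=2l\,t_{M_1}.
\]
These constants do not depend on $i$. As $L$ is admissible,
$\eps_{r+1}(L)>N>t''$. Let $j$ be sufficiently divisible. Let
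$\fb\subset\O=\O_{X_\U,F}$ be generated by the sections in $\Gamma(jL)$
of multiplicity at least $t''j$ at $x$. By Lemma~\ref{differentiate},
$\fb\subset I^{M_1j}$. Since $\dim_xB(L,x,t'')\leq r$, the variety $F$
is a component of $B(L,x,t'')$. Thus $I^{m_0}\subset\fb$ for some
$m_0$. Since $L$ is big, $I\O$ is generated by elements of some
$\Gamma(j'L)$.

Let $J=(z_1^\nu,z_2,\dots,z_s)\subset\O$, where $\nu=1$ or $2$. If
$s=0$ we take only $\nu=1$, and $J=0$. Let $q\gg0$; from now on $O(1)$
denotes a quantity bounded independently of $q$. Choose a longest
product of our generators of $\fb$ which is not in $J^{[q]}$. It has at
most $(n+1)q/(M_1j)$ factors, because $I^{(n+1)q}\subset J^{[q]}$.
After multiplying it by fewer than $m_0$ generators of $I$, we obtain
\begin{equation}\label{small}
\sigma\in\Gamma(j_qL),\qquad (C+g)\,l\,j_q\leq q/2+O(1),
\end{equation}
with $\sigma\notin J^{[q]}$ and $I\sigma\subset J^{[q]}$. The socle of
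$\O/J^{[q]}$ is generated by one monomial, so
\[
\sigma\equiv u\,z_1^{(\nu-1)q}(z_1\cdots z_s)^{q-1}\pmod{J^{[q]}},
\qquad u\in\U(Y)^\times.
\]
By Lemma~\ref{leading}, $u\in H^0(Y,P_{j_q})$.

\smallskip
\emph{Step 3: taking the trace.} Fix $0\neq\alpha\in H^0(Y,\A_i)$. We
claim that there is a very ample subsystem
$\Sigma\subset H^0(Y,K_Y+gG)$ with the following property. For every
$\chi\in\Sigma$ there is a section
\begin{equation}\label{extend}
\phi\in\Gamma(L_{i+1}),\qquad
\phi\equiv z_1^{\nu-1}\alpha\chi\pmod J.
\end{equation}

By \eqref{induction} the elements of $\alpha S_g$ are sections of
$\Lambda\O_Y$. Placed in degree one, they are therefore integral over
the graded ring $\bigoplus_m\Lambda^m$, by the valuative criterion.
Since $\Lambda$ is birational, they lie in the normalization of this
ring. Let $\rho\in\Lambda^{j_0}$ be a nonzero element of the conductor.
Then $\rho\alpha^mS_{gm}\subset\Lambda^{m+j_0}$ for all $m$. Choose
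also $j_1$ and $0\neq\kappa\in H^0(X,K_X+j_1L)$. These choices do not
depend on $q$.

Put $m=q-j_q-j_0-j_1$. For $\psi\in S_{gm}$, choose
$\tilde\psi\in\Gamma((m+j_0)L)$ restricting to $\rho\alpha^m\psi$. Then
$\kappa\sigma\tilde\psi\in\Gamma(K_X+qL)$. By (T1) and (T3), the
section $\phi=T(\kappa\sigma\tilde\psi)$ lies in $\Gamma(L_{i+1})$, and
\[
\phi\equiv z_1^{\nu-1}\alpha\,T_Y(w\psi)\pmod J,\qquad
w=\frac{\kappa|_F\,\rho}{\alpha^{j_0+j_1}}\cdot\frac{u}{\alpha^{j_q}}.
\]
If $r=0$ this proves the claim, with $\Sigma=\U$. Let $r\geq1$. Both
$u$ and $\alpha^{j_q}$ lie in $H^0(Y,P_{j_q})$. By \eqref{degree}, the
polar divisor of $w$ has degree at most $Cj_q+O(1)$. By \eqref{cone}
there are $e\leq Cj_q+O(1)$ and $0\neq w'\in S_e$ with
$\dv(ww')+K_Y+eG\geq0$. By \eqref{small}, the effective divisor
\[
\dv(ww')+K_Y+(e+g(q-m))G
\]
has degree at most $q/2+O(1)<q$. Also $gm-e\geq gq-q/2-O(1)\geq2rq$.
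So Lemma~\ref{veryample} shows that $\Sigma=T_Y(ww'S_{gm-e})$ is a very
ample subsystem of $H^0(Y,K_Y+gG)$, as claimed.

\smallskip
\emph{Step 4: the induction step.} Take $\nu=1$ in \eqref{extend}. Then
$\alpha\Sigma\subset\Lambda_{i+1}$, so $\Lambda_{i+1}$ is birational.
Let $\alpha$ vary. Since $\A_i$ is globally generated,
\[
\Lambda_{i+1}\O_Y\supset\A_i(K_Y+gG)\supset\A_{i+1}(gG).
\]

It remains to show that $\Gamma(L_{i+1})$ is generically finite. Fix
$\alpha$. Choose a generic point $y$ of $F$ at which $Y\dashrightarrow F$
is an isomorphism, outside the supports of $\dv\alpha$, $K_Y$ and $G$.
By the case $\nu=1$, the system $\Gamma(L_{i+1})$ has no base point at
$y$ and separates the tangent vectors to $F$ at $y$. Let $v$ be a
tangent vector at $y$ which is not tangent to $F$. Choose the
parameters so that $v(z_1)=1$ and $v(z_2)=\dots=v(z_s)=0$. Apply
\eqref{extend} with $\nu=2$ and $\chi(y)\neq0$. The congruence holds in
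$\O_y$, since the complete intersection $(z_1^2,z_2,\dots,z_s)$ has no
embedded component. Hence $\phi(y)=0$ and $v(\phi)\neq0$. So
$|L_{i+1}|$ is unramified at $y$, and $L_{i+1}$ is admissible. This
proves \eqref{induction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $t'_0=1$ and $t'_{r+1}=N(n,t'_r)+1$, and let $N(n)$ be the largest
of $t'_1,\dots,t'_{n+1}$. We have $e_0=0$ and $e_{n+1}=\infty$. So
there is an $r\leq n$ with $e_r<t'_r$ and $e_{r+1}\geq t'_{r+1}$. Apply
Proposition~\ref{gap}.
\end{proof}

\begin{corollary}\label{free}
Let $p>N(n)$. A normal projective $n$-fold whose canonical divisor is
not pseudo-effective is separably uniruled. A smooth projective
$n$-fold carries a nonconstant free rational curve if and only if its
canonical divisor is not pseudo-effective.
\end{corollary}

\begin{proof}
By Theorem~\ref{main} such a variety is birational to a smooth family
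of separably rationally connected varieties of positive dimension over
a smooth base. A very free curve in a fibre is free in the total space,
which is therefore separably uniruled. This property is birational, and
for smooth projective varieties it is equivalent to the existence of a
free curve (see \cite[IV.1.9]{Kol}). Conversely, a nonconstant free
curve moves in a covering family and has negative canonical degree.
\end{proof}

\section{Separable rational connectedness}\label{towers}

To iterate Theorem~\ref{main} we must lift very free curves through a
fibration. By the theorem of de Jong and Starr \cite{dJS}, a smooth
projective separably rationally connected variety over the function
field of a curve over $k$ has a rational point. Tameness forces the
resulting section into the smooth locus.

\begin{lemma}\label{lift}
Let $Z/k$ be a smooth variety, not necessarily proper, which is a point
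or carries a very free rational curve. Let $V/k(Z)$ be smooth,
projective, tame and separably rationally connected, of positive
dimension. Then some smooth variety with function field $k(Z)(V)$
carries a very free rational curve.
\end{lemma}

\begin{proof}
We may assume that $\dim Z>0$. A general deformation of a very free
curve avoids any given closed subset of codimension at least two (see
\cite[II.3.7]{Kol}), so we may remove such subsets from $Z$. Spread out
$V$ over the complement of a divisor $D$, and use the models provided
by tameness at the generic points of $D$. After removing a subset of
codimension two we have a proper flat morphism $f:X'\to Z$, with $X'$
and $D$ smooth. Its fibres outside $D$ are smooth and separably
rationally connected. The regular points of $f^{-1}(D)$ at which $f$ is
not smooth form a constructible set, which dominates no component of
$D$. So we may assume that this set is empty.

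Let $\gamma:\P^1\to Z$ be a general very free curve. It is transversal
to $D$, because $H^1(\P^1,\gamma^*T_Z(-2))=0$ and the vectors tangent
to $D$ have codimension two in the tangent bundle. By \cite{dJS},
$\gamma$ lifts to $X'$. A local equation of $D$ vanishes to order one
along the lift. So the lift meets $f^{-1}(D)$ only at regular points,
and it lies in the smooth locus of $f$. Attach sufficiently many very
free curves in general fibres and smooth the comb (see
\cite[II.7, IV.6.10]{Kol}). This gives a lift $\gamma'$ of $\gamma$ in
the smooth locus of $f$ such that $\gamma'^*T_{X'/Z}$ is ample. Then
$\gamma'^*T_{X'}$ is an extension of ample bundles, so it is ample.
\end{proof}

\begin{theorem}\label{quotient}
Let $X/k$ be a smooth projective $n$-fold, where $p>N(n)$, which is not
separably rationally connected. Then there is a dominant separable
rational map $X\dashrightarrow Z$, with $\dim Z>0$, such that every
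normal projective model of $Z$ has pseudo-effective canonical divisor.
If $K_X$ is not pseudo-effective, we may take $\dim Z<n$.
\end{theorem}

\begin{proof}
Put $E_0=k(X)$. If some normal projective model of $E_i$ has a
canonical divisor which is not pseudo-effective, use
Theorem~\ref{main} to choose $E_{i+1}\supset k$ such that $E_i/E_{i+1}$
is $N(n)$-good. The transcendence degree drops, so the process ends
with a field $E_m$, and $k(X)/E_m$ is separable. Suppose that $E_m=k$.
Then by Lemma~\ref{lift} and descending induction, a smooth model of
$k(X)$ carries a very free curve. So $X$ is separably rationally
connected (see \cite[IV.3]{Kol}), contrary to the hypothesis. Hence we
may take for $Z$ a model of $E_m$.
\end{proof}

\section{Coda: tensor differentials and Mumford's question}

We can now prove the criterion of \cite{CDP} in large characteristic.

\begin{theorem}\label{criterion}
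Let $X/k$ be a smooth projective $n$-fold, where $p>N(n)$, and let $H$
be an ample line bundle on $X$. The following are equivalent.
\begin{enumerate}
\item $X$ is separably rationally connected.
\item There is an integer $C>0$ such that
$H^0(X,(\Omega^1_X)^{\otimes m}\otimes H^j)=0$ whenever $j\geq1$ and
$m\geq Cj$.
\item For $m\geq1$, no invertible subsheaf of $(\Omega^1_X)^{\otimes m}$
is pseudo-effective.
\item For $1\leq r\leq n$, no invertible subsheaf of $\Omega^r_X$ is
pseudo-effective.
\end{enumerate}
\end{theorem}

\begin{proof}
If (1) holds, then very free curves of some fixed $H$-degree $e$ cover
a dense subset of $X$, and (2) holds with $C=e+1$. If
$\mathcal N\subset(\Omega^1_X)^{\otimes m}$ is pseudo-effective, then a
power of $\mathcal N^C\otimes H$ has a nonzero section. So (2) implies
(3). Antisymmetrization embeds $\Omega^r_X$ in
$(\Omega^1_X)^{\otimes r}$, so (3) implies (4).

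Suppose that (1) fails. Take $f:X\dashrightarrow Z$ as in
Theorem~\ref{quotient}, with $Z$ normal and projective of dimension
$r$. Only finitely many prime divisors of $X$ have image of codimension
at least two. The valuations which they induce on $k(Z)$ are
divisorial, so we may replace $Z$ by a higher normal model on which
they have centres of codimension one. Then, outside a subset of
codimension two in $X$, the map $f$ is a morphism to the smooth locus
of $Z$. Since $f$ is separable, $f^*\omega_Z$ extends to an invertible
subsheaf $\mathcal N\subset\Omega^r_X$. Let $H_Z$ be ample on $Z$. For
every $m>0$ a multiple of $mK_Z+H_Z$ has a nonzero section, which pulls
back to $X$. Thus $\mathcal N$ is pseudo-effective, and (4) fails.
\end{proof}

\begin{corollary}\label{fourfolds}
Let $X/k$ be a smooth projective $n$-fold, where $p>\max(N(n),5)$, such
that $H^0(X,(\Omega^1_X)^{\otimes m})=0$ for all $m>0$. Then $X$ is
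separably rationally connected in each of the following cases.
\begin{enumerate}
\item $n\leq3$, or $n=4$ and $K_X$ is not pseudo-effective.
\item Over $k$ and in dimension at most $n$, every variety has a smooth
projective model, and every smooth projective variety with
pseudo-effective canonical class has a nonzero plurigenus.
\end{enumerate}
\end{corollary}

\begin{proof}
Otherwise take $Z$ as in Theorem~\ref{quotient}. In case (1) we have
$\dim Z\leq3$. In these dimensions the two statements in (2) are
theorems for $p>5$ (see \cite{CP}, \cite{HX}, \cite{XZ}). So in both
cases a smooth projective model of $Z$ has a nonzero pluricanonical
form. By separability its pull-back is a nonzero section of some
$(\Omega^1_X)^{\otimes m}$ with $m>0$, a contradiction.
\end{proof}

\begin{remark}
The bound on $p$ in Corollary~\ref{free} must grow with $n$, as the
familiar wild hypersurface bundles show. Let $B$ be an ordinary abelian
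variety of dimension $p$, and let $L_1,\dots,L_p$ be a basis of the
$p$-torsion of its Picard group. The associated logarithmic forms
$\eta_1,\dots,\eta_p$ trivialize $\Omega^1_B$. So the hypersurface
\[
X=\{y_0^p+\dots+y_p^p=0\}\subset\P(\O_B\oplus L_1\oplus\dots\oplus L_p)
\]
is smooth of dimension $2p-1$. Its canonical class is numerically
$\O(-1)$, which is not pseudo-effective. The image of the differential
of $X\to B$ is the kernel of the surjection
$\sum y_i^p\eta_i:\O_X^{\oplus p}\to\O_X(p)$. Every rational curve lies
in a fibre, and this quotient of $T_X$ has negative degree on it. So no
nonconstant rational curve on $X$ is free.
\end{remark}

\begin{remark}
Our proof does not give a value for $N(n)$, because
Proposition~\ref{bounded} rests on noetherian induction. All the other
constants are explicit in terms of the integer $l$ of that proposition.
We do not know whether a bound linear in $n$ suffices in
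Corollary~\ref{free}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ADK} D.~Abramovich, J.~Denef and K.~Karu, \emph{Weak
toroidalization over non-closed fields}, Manuscripta Math.
\textbf{142} (2013).

\bibitem{AI} F.~Ambro and A.~Ito, \emph{Successive minima of line
bundles}, Adv. Math. \textbf{365} (2020).

\bibitem{Bir19} C.~Birkar, \emph{Anti-pluricanonical systems on Fano
varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem{Bir21} C.~Birkar, \emph{Singularities of linear systems and
boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and
T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler
manifold and varieties of negative Kodaira dimension}, J. Algebraic
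Geom. \textbf{22} (2013).

\bibitem{CDP} F.~Campana, J.-P.~Demailly and T.~Peternell,
\emph{Rationally connected manifolds and semipositivity of the Ricci
curvature}, in Recent advances in algebraic geometry, Cambridge Univ.
Press, 2015.

\bibitem{CP} V.~Cossart and O.~Piltant, \emph{Resolution of
singularities of threefolds in positive characteristic I, II},
J. Algebra \textbf{320} (2008) and \textbf{321} (2009).

\bibitem{dJS} A.~J.~de Jong and J.~Starr, \emph{Every rationally
connected variety over the function field of a curve has a rational
point}, Amer. J. Math. \textbf{125} (2003).

\bibitem{Dem} J.-P.~Demailly, \emph{A numerical criterion for very
ample line bundles}, J. Differential Geom. \textbf{37} (1993).

\bibitem{Den} J.~Denef, \emph{Geometric proofs of theorems of
Ax--Kochen and Er\v{s}ov}, Amer. J. Math. \textbf{138} (2016).

\bibitem{EKL} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local
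positivity of ample line bundles}, J. Differential Geom. \textbf{42}
(1995).

\bibitem{ELN} L.~Ein, R.~Lazarsfeld and M.~Nakamaye,
\emph{Zero-estimates, intersection theory, and a theorem of Demailly},
in Higher-dimensional complex varieties, de Gruyter, 1996.

\bibitem{FL} M.~Fulger and B.~Lehmann, \emph{Zariski decompositions of
numerical cycle classes}, J. Algebraic Geom. \textbf{26} (2017).

\bibitem{GLP} Y.~Gongyo, Z.~Li, Z.~Patakfalvi, K.~Schwede, H.~Tanaka
and R.~Zong, \emph{On rational connectedness of globally $F$-regular
threefolds}, Adv. Math. \textbf{280} (2015).

\bibitem{HX} C.~Hacon and C.~Xu, \emph{On the three dimensional minimal
model program in positive characteristic}, J. Amer. Math. Soc.
\textbf{28} (2015).

\bibitem{HK} J.-M.~Hwang and J.~Keum, \emph{Seshadri-exceptional
foliations}, Math. Ann. \textbf{325} (2003).

\bibitem{Jiang} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg
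vanishing for threefolds of Fano type in large characteristics},
arXiv:2611.32354.

\bibitem{Kato} K.~Kato, \emph{Toric singularities}, Amer. J. Math.
\textbf{116} (1994).

\bibitem{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic
varieties}, Springer, 1996.

\bibitem{LT} B.~Lehmann and S.~Tanimoto, \emph{Geometric Manin's
conjecture in characteristic $p$}, arXiv:2601.09227.

\bibitem{MM} Y.~Miyaoka and S.~Mori, \emph{A numerical criterion for
uniruledness}, Ann. of Math. \textbf{124} (1986).

\bibitem{MS} M.~Musta\c{t}\u{a} and K.~Schwede, \emph{A Frobenius
variant of Seshadri constants}, Math. Ann. \textbf{358} (2014).

\bibitem{Niz} W.~Nizio\l, \emph{Toric singularities: log-blow-ups and
global resolutions}, J. Algebraic Geom. \textbf{15} (2006).

\bibitem{PW} Z.~Patakfalvi and J.~Waldron, \emph{Singularities of
general fibers and the LMMP}, Amer. J. Math. \textbf{144} (2022).

\bibitem{Sch} K.~Schwede, \emph{A canonical linear system associated to
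adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math.
\textbf{696} (2014).

\bibitem{Siu} Y.-T.~Siu, \emph{Invariance of plurigenera}, Invent.
Math. \textbf{134} (1998).

\bibitem{XZ} C.~Xu and L.~Zhang, \emph{Nonvanishing for 3-folds in
characteristic $p>5$}, Duke Math. J. \textbf{168} (2019).

\bibitem{Zhu} Y.~Zhu, \emph{Fano hypersurfaces in positive
characteristic}, C. R. Math. \textbf{362} (2024).

\end{thebibliography}

\end{document}
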